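\documentclass{amsart}

\usepackage{amssymb,amsmath}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand\R{\mathbb{R}}
\newcommand\T{\mathbb{T}}
\newcommand\e{\mathrm{e}}
\newcommand\eps{\varepsilon}
\newcommand\vt{\vartheta}
\newcommand\tB{\widetilde B}
\newcommand\tw{\widetilde w}
\newcommand\tv{\widetilde v}
\newcommand\tphi{\widetilde\phi}
\newcommand\norm[2]{\Vert{#1}\Vert_{#2}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\diag}{diag}

\begin{document}


\title[The best constant in the Calder\'on--Zygmund inequality]
{The best constant \\ in the Calder\'on--Zygmund inequality \\ for large exponents}
\author{Claude}
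\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the inequality $\norm{D^2u}{p}\le K\norm{\Delta u}{p}$ for real
functions on $\R^d$, where the Hessian is measured in the Hilbert--Schmidt norm.
We prove that, when $p$ exceeds an absolute constant, the best value of $K$ is
$\bigl((1+(p-1)^2)/2\bigr)^{1/2}$ in every dimension $d\ge2$. The same number is
then the best constant for the Ornstein--Uhlenbeck operator.
In the plane the formula is known to hold for all $p\ge2$. We show that
in every higher dimension it fails for $p$ slightly larger than $2$.
\end{abstract}

\maketitle

\section{Introduction}

Let $D^2u$ be the Hessian of a real function $u$ on $\R^d$, and write $|A|$
for the Hilbert--Schmidt norm of a matrix $A$. For $1<p<\infty$, let $K(p,d)$
be the least constant such that
\begin{equation}\label{CZ}
\norm{D^2u}{p}\le K(p,d)\,\norm{\Delta u}{p}
\qquad\forall u\in C_c^\infty(\R^d).
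\end{equation}
Thus $K(p,d)$ is the norm of the matrix $(R_iR_j)$ of second-order Riesz
transforms on the real space $L^p(\R^d)$. It is finite by the theorem of
Calder\'on and Zygmund \cite{CZ}, and Stein's inequality for the vector of Riesz
transforms \cite{St} implies that it is bounded in $d$. Plancherel's formula gives
$K(2,d)=1$.

Sharp bounds for scalar combinations of the $R_iR_j$ have been known for some
time. For instance, $R_1^2-R_2^2$ has norm $p-1$ when $p\ge2$. The upper bound was
deduced from Burkholder's work on martingale transforms \cite{Bu} in
\cite{NV,BM}, and the lower bound was found in \cite{GMS}. Boros, Sz\'ekelyhidi and
Volberg \cite{BSV} computed the norm of the pair $(R_1^2-R_2^2,\tau I)$, and
their examples show that for $p\ge2$ and $d\ge2$ the constant $K(p,d)$ is at least
$$
K_p=\Bigl(\frac{1+(p-1)^2}{2}\Bigr)^{1/2}.
$$

In the plane one has $2|D^2u|^2=|\Delta u|^2+|\mathcal S\Delta u|^2$, where $\mathcal S$ is the
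Beurling--Ahlfors transform. Iwaniec's conjecture that $\mathcal S$ has norm $p-1$ for
$p\ge2$ was recently proved by Agazzi et al.\ \cite{Aetal}, after Guerra \cite{Gu} had
obtained sharp inequalities for real functions. By Minkowski's inequality it follows that
$K(p,2)=K_p$ for all $p\ge2$. At the endpoint $p=1$, Ba\~nuelos, Hormozi and
Volberg \cite{BHV} found the weak type norm of $(R_iR_j)$ for $d=2,3$.
When $d\ge3$, we know of no exponent $p>2$ for which $K(p,d)$ has been determined.

We ask whether the additional variables increase the constant. The answer depends
on $p$. There is an absolute constant $p_0$ such that $K(p,d)=K_p$ for all
$p\ge p_0$ and all $d\ge2$. On the other hand, $K(p,3)>K_p$ when $p$ is slightly
larger than $2$. Since $p_0$ does not depend on $d$, we also obtain the best
constant for $p\ge p_0$ in Meyer's inequality \cite{Me} between the Hessian and the
Ornstein--Uhlenbeck operator. The order of growth of that constant as $p\to1$ was
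found in \cite{CCLZ}.

The upper bound is a quasiconcavity inequality on symmetric matrices, so that
it cannot be settled just by checking rank-one directions (see \cite{ABGP} for
Morrey's problem in this setting). We modify Burkholder's function by means of the
cubic invariant of the Hessian, and show that its integral increases along a
parabolic flow. Monotonicity along the heat flow is the method of Nazarov and
Volberg \cite{NV}, and Bruno and Pasqualotto \cite{BP} used it to prove
quasiconvexity. Our flow is fully nonlinear, and it is chosen together with two
null Lagrangians. A comparison of an arbitrary symmetric matrix with one of rank two
then reduces the monotonicity to the positivity of a quadratic form in three
variables, in which the dimension does not appear.

This comparison is proved in Section~\ref{s:prel}, where we also fix notation.
Section~\ref{s:res} contains the statement of Theorem~\ref{t:main} and its
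Gaussian corollary. The theorem is proved in Sections~\ref{s:bell}--\ref{s:low}.

\section{Preliminaries}\label{s:prel}

All functions are real valued, and $\T=\R/2\pi\mathbb Z$. With a symmetric
$d\times d$ matrix $A$ we associate the invariants
$$
f=\tr A,\qquad s=\tfrac12\tr A^2,\qquad r=\tfrac13\tr A^3.
$$
Note that $|r|\le s^{3/2}$. If $A=D^2u$ with $u\in W^{3,2}(\T^d)$, the symmetry of
the third derivatives gives
\begin{equation}\label{divA}
\dv A=\nabla f,\qquad \dv A^2=A\nabla f+\nabla s.
\end{equation}
Since $\Delta A=D^2f$, we also have
\begin{equation}\label{null}
\int_{\T^d}\Bigl(\sum_i\tr(\partial_iA\,\partial_i\Gamma)
-\nabla f\cdot\dv\Gamma\Bigr)=0
\end{equation}
for every symmetric matrix field $\Gamma$ in $W^{1,2}(\T^d)$.

The next lemma is the reason why our estimates do not depend on $d$.

\begin{lemma}\label{l:two}
Let $a_1,\dots,a_d$ be real numbers, not all zero. There is a unique pair
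$\alpha\ge0\ge\beta$ such that
$$
\alpha^2+\beta^2=\sum a_j^2,\qquad \alpha^3+\beta^3=\sum a_j^3,
$$
and $\beta\le a_j\le\alpha$ for all $j$. Given real numbers $z_1,\dots,z_d$, there
exist $z_+$ and $z_-$ such that
\begin{equation}\label{zpm}
\alpha z_++\beta z_-=\sum a_jz_j,\qquad
\alpha^2z_++\beta^2z_-=\sum a_j^2z_j,
\end{equation}
and such that, for every affine function $W$ which is positive on $[\beta,\alpha]$,
\begin{equation}\label{gram}
W(\alpha)z_+^2+W(\beta)z_-^2\le\sum W(a_j)z_j^2.
\end{equation}
\end{lemma}

\begin{proof}
Set $R^2=\sum a_j^2$. Along the quarter circle $\alpha^2+\beta^2=R^2$,
$\alpha\ge0\ge\beta$, the function $\alpha^3+\beta^3$ is strictly monotone with range
$[-R^3,R^3]$. This determines $\alpha$ and $\beta$. If $a_1>\alpha$, then
$\sum_{j>1}a_j^2<\beta^2$, whence $\sum a_j^3>\alpha^3-|\beta|^3$, which is
impossible. So $a_j\le\alpha$ for all $j$, and likewise $a_j\ge\beta$.

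If $\beta=0$, then $\sum a_j^2(\alpha-a_j)=0$. Hence one $a_j$ equals $\alpha$ and the
others vanish, and we take $z_+=z_j$ and $z_-=0$. The case $\alpha=0$ is symmetric.

If $\alpha\beta\ne0$, the system \eqref{zpm} has a unique solution. Let $\ell$ be the
affine function with $\alpha\ell(\alpha)=W(\alpha)z_+$ and
$\beta\ell(\beta)=W(\beta)z_-$, and let $I$ be the left-hand side of \eqref{gram}.
By \eqref{zpm} and the Cauchy--Schwarz inequality,
$$
I^2=\Bigl(\sum a_j\ell(a_j)z_j\Bigr)^2
\le\sum W(a_j)z_j^2\;\sum a_j^2\,\frac{\ell(a_j)^2}{W(a_j)}.
$$
The function $\ell^2/W$ is convex on $[\beta,\alpha]$, so it lies below its chord.
The measures $\sum a_j^2\delta_{a_j}$ and $\alpha^2\delta_\alpha+\beta^2\delta_\beta$
have the same mass and the same first moment. Therefore the last sum is at most
$\alpha^2\ell(\alpha)^2/W(\alpha)+\beta^2\ell(\beta)^2/W(\beta)=I$.
\end{proof}

The lower bounds will come from laminates. To \emph{split} an atom of a measure on
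the diagonal matrices means to replace it by two atoms, which differ from it in one
and the same entry, preserving mass and barycentre. By a \emph{laminate} we mean
a probability measure obtained from a point mass by finitely many splittings. We
shall use the following standard fact (see \cite{BSV} and \cite[Lemma~4.1]{BHV}).
For each laminate $\nu$ with barycentre $0$, there are functions $u_j$ in
$C_c^\infty((0,1)^d)$ whose Hessians are uniformly bounded and converge in
distribution to $\nu$. Consequently,
\begin{equation}\label{lam}
\int|A|^p\,d\nu\le K(p,d)^p\int|\tr A|^p\,d\nu.
\end{equation}

We write
$$
k=p-1,\qquad h=1/p.
$$
In Sections~\ref{s:bell} and~\ref{s:diff}, the letters $c$ and $C$ stand for
positive absolute constants, and ``$p$ is large'' means that $p$ exceeds an
absolute constant. Subscripts which name a variable denote partial derivatives.

\section{Statements of results}\label{s:res}

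\begin{theorem}\label{t:main}
There exist absolute constants $p_0$ and $p_1$ in $(2,\infty)$ with the following
properties.
\begin{enumerate}
\item[(i)] If $p\ge p_0$ and $d\ge2$, then
$$
K(p,d)=K_p=\Bigl(\frac{1+(p-1)^2}{2}\Bigr)^{1/2}.
$$
Moreover, $\norm{D^2u}{p}\le K_p\norm{\Delta u}{p}$ for all $u$ in $C^\infty(\T^d)$.
\item[(ii)] If $2<p<p_1$ and $d\ge3$, then $K(p,d)>K_p$.
\end{enumerate}
\end{theorem}

\begin{remark}
By (ii), some restriction on $p$ is necessary in (i). We obtain $p_0$ by
perturbing an explicit inequality that holds in the limit $p=\infty$, and we have
not computed it. For $d\ge3$ and $2<p<p_0$, the value of $K(p,d)$ is left open.
\end{remark}

Let $\gamma$ be the standard Gaussian measure on $\R^d$, and let
$\mathcal L=-\Delta+x\cdot\nabla$ be the Ornstein--Uhlenbeck operator.

\begin{corollary}
If $p\ge p_0$ and $d\ge2$, then
$$
\norm{D^2u}{L^p(\gamma)}\le K_p\,\norm{\mathcal Lu}{L^p(\gamma)}
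\qquad\forall u\in C_c^\infty(\R^d),
$$
and $K_p$ is the best constant.
\end{corollary}

\begin{proof}
We use the familiar passage to Gauss space through the central limit theorem.
Give $\T^{dN}$ its normalised measure, and set
$S_i=(2/N)^{1/2}\sum_{j=1}^N\cos\theta_{ij}$ for $i=1,\dots,d$. As $N\to\infty$, the
law of $S=(S_1,\dots,S_d)$ tends to $\gamma$. The vectors $\nabla S_i$ are orthogonal, and
their lengths are bounded and tend to $1$ in probability. For $U=u(S)$,
$$
\Delta U=\sum_i|\nabla S_i|^2\,\partial_i^2u(S)-S\cdot\nabla u(S),
$$
and $D^2U$ differs from $\sum_{i,l}\partial_i\partial_lu(S)\,\nabla S_i\otimes\nabla S_l$ by a
matrix of operator norm $O(N^{-1/2})$. Compressing $D^2U$ to the span of the
$\nabla S_i$, we see that $\liminf\norm{D^2U}{p}\ge\norm{D^2u}{L^p(\gamma)}$, whereas
$\norm{\Delta U}{p}\to\norm{\mathcal Lu}{L^p(\gamma)}$. The inequality now follows from
Theorem~\ref{t:main}~(i) on $\T^{dN}$. Testing it on $u(\cdot/\delta)$ and letting
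$\delta\to0$, we find that no constant smaller than $K(p,d)$ is admissible.
\end{proof}

To prove the upper bound in (i), we construct in Section~\ref{s:bell} a function
$B(A)$ which majorises a positive multiple of $|A|^p-K_p^p|\tr A|^p$, together with an elliptic
operator $\phi(D^2u)$. Section~\ref{s:diff} contains the inequality which says,
formally, that $\int B(D^2u)$ increases along the flow $\partial_tu=\phi(D^2u)$. In
Section~\ref{s:flow} we discretise this flow and deduce that $\int B(D^2u)\le0$.
The lower bound in (i), and part (ii), are proved in Section~\ref{s:low}.

\section{The Bellman function}\label{s:bell}

We define four functions $B$, $\phi$, $w$ and $v$ of $(f,s,r)$ on the set where
$s>0$ and $|r|\le s^{3/2}$. The last two will be the coefficients of the field
$\Gamma$ in \eqref{null}. Throughout, $p$ is large. Set
$$
\xi=\frac{pf}{2\sqrt s},\qquad \vt=\frac r{s^{3/2}}.
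$$
We call $\{|\xi|\le3/2\}$ the \emph{inner region} and $\{|\xi|\ge3/2\}$ the
\emph{outer region}.

The following formulae make sense for $|\xi|\le3$, and they define the four
functions in the inner region. Let
$$
\eps=\frac{f^3/6-fs+r}{f^2/2-s},\qquad x=f+\frac{\eps}{k^2},\qquad
y=\bigl(k^2x^2+4s-(1+k^2)f^2\bigr)^{1/2},
$$
and put $\lambda=(y+x)/2$ and $\mu=(y-x)/2$. For a matrix, $\eps$ is the
quotient of the third and the second elementary symmetric functions of the
eigenvalues. Observe that
\begin{equation}\label{ysq}
y^2=4s-f^2+2f\eps+\eps^2/k^2.
\end{equation}
Let $\lambda_0=(\sqrt{4s-f^2}+f)/2$ and $\mu_0=(\sqrt{4s-f^2}-f)/2$ be the values of $\lambda$ and $\mu$ when
$\eps=0$. We set
\begin{equation}\label{defB}
B=2^{-p}\,(y-k|x|)\,(y+|x|)^k+\kappa\,\eps^2s^{p/2-1},\qquad
\phi=\frac2p\;\frac{\lambda_0^p-\mu_0^p}{\lambda_0^k+\mu_0^k}.
\end{equation}
The first term of $B$ is Burkholder's function of $x$ and $y$. The small absolute constant
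$\kappa>0$ will be fixed in the first step of the proof of
Proposition~\ref{p:Q}. Further, let
$$
m=\frac{2(k-1)(\lambda\mu)^k}{(\lambda+\mu)(\lambda^k+\mu^k)},\qquad
v=\frac1\lambda\Bigl[m-\frac{k-1}{4k\mu^2}\,(y^2m+2\lambda^p)\Bigr]
\quad\text{for }x\ge0.
$$
Then $v=0$ when $x=0$. We extend $v$ to a function of $(x,y)$ that is odd in $x$, and set
$$
w=m-xv.
$$
Across the surface $x=0$, the function $B$ is of class $C^2$, and $w$ and $v$ are of
class $C^1$. Under the map $(f,r)\mapsto(-f,-r)$, the functions $B$ and $w$ are even,
while $\phi$ and $v$ are odd. The definitions are made so that, for $\eps=0$ and $x\ge0$,
\begin{equation}\label{forced}
\begin{aligned}
y^2(w+xv)&=2(k-1)\lambda^p-p(k-1)\lambda^k\phi,\\
\mu^2(w-\mu v)&=\frac{k-1}{4k}\,\bigl(y^2(w+xv)+2\lambda^p\bigr).
\end{aligned}
\end{equation}

By homogeneity, we may write
\begin{equation}\label{profiles}
B=s^{p/2}\,\tB,\qquad w=p\,s^{p/2-1}\,\tw,\qquad v=s^{(p-3)/2}\,\tv,\qquad
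\phi=2h\,s^{1/2}\,\tphi,
\end{equation}
where the profiles $\tB$, $\tw$, $\tv$ depend on $(h,\xi,\vt)$, and $\tphi$ on
$(h,\xi)$. When $s=1$, the quantities $\eps$, $\lambda$, $\mu$ and $X=px/2$ are smooth
functions of $(h,\xi,\vt)$ up to $h=0$. Using \eqref{ysq}, we find that
\begin{gather*}
\eps=-\vt+O(h),\qquad X=\xi+O(h),\\
\lambda=1+h(1-\vt/2)\xi+O(h^2),\qquad \mu=1-h(1+\vt/2)\xi+O(h^2).
\end{gather*}
Hence $\lambda^p=\exp(h^{-1}\log\lambda)$, $\mu^p$, $hm$ and
$h^{-1}[1-(k-1)y^2/(4k\mu^2)]$ are smooth up to $h=0$. It follows that the profiles given by the
formulae for $x\ge0$ are smooth on $[0,h_0]\times[-3,3]\times[-1,1]$ for some
$h_0>0$. At $h=0$ one has
\begin{equation}\label{limit}
\tB=(1-\xi)\,\e^{(1-\vt/2)\xi}+\kappa\vt^2,\qquad
\tw=\frac{\e^{-\vt\xi/2}}{2\cosh\xi},\qquad \tphi=\tanh\xi.
\end{equation}

In the outer region we keep \eqref{profiles} and change the profiles. For
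$\xi\ge3/2$, put $\rho=2\xi/3$. We let $\tw$ and $\tv$ retain their values at
$\xi=3/2$, and set
\begin{equation}\label{outer}
\tphi=\rho\,\tphi(h,3/2),\qquad \tB=b_0(h,\vt)+b_1(h,\vt)\,\rho-\rho^p/p.
\end{equation}
Here $b_1=1+\frac32\tB_\xi(h,3/2,\vt)$ and $b_0=\tB(h,3/2,\vt)-b_1+h$ are computed
from the inner profile, so that $B$ is of class $C^1$ across $\xi=3/2$. For
$\xi\le-3/2$, the four functions are defined by their parities.

Regarded as functions of the matrix $A$, and set equal to $0$ at $A=0$, the
functions $B$, $w$, $v$ and $\phi$ are positively homogeneous of degrees $p$, $p-2$, $p-3$
and $1$. They are piecewise smooth, and $w$, $v$, $\phi$ and the gradient
$$
DB(A)=B_fI+B_sA+B_rA^2
$$
are locally Lipschitz. Since $\tw\ge c$ and $|\tv|\le C$, for large $p$ we have
\begin{equation}\label{wpos}
w+2vt>0\qquad\text{if }|t|\le\sqrt{2s}.
\end{equation}

The function $\phi$ depends only on $f$ and $|A|$, and it vanishes when $f=0$. Its
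derivative in $f$ is $\tphi_\xi$, which lies between two positive absolute
constants $c_0$ and $C_0$. Its derivative in $|A|$ is
$\sqrt2\,h(\tphi-\xi\tphi_\xi)=O(h)$. Thus, for large $p$,
\begin{equation}\label{phi1}
c_0f^2\le f\phi\le C_0f^2,
\end{equation}
and for any two symmetric matrices $A$ and $M$ there is $\theta$ in $[c_0,C_0]$ such that
\begin{equation}\label{phi2}
|\phi(A+M)-\phi(A)-\theta\tr M|\le\tfrac12c_0|M|.
\end{equation}

\begin{lemma}\label{l:major}
If $p$ is large, there is $c_p>0$ such that
$B(A)\ge c_p\bigl(|A|^p-K_p^p\,|\tr A|^p\bigr)$ for all symmetric matrices $A$.
\end{lemma}

\begin{proof}
We may assume that $s=1$ and $f\ge0$. Set
$\sigma=K_pf/\sqrt2=\xi\,(h^2+(1-h)^2)^{1/2}$, so that $y^2-k^2x^2=4(1-\sigma^2)$.
For $|\sigma-1|\le1/4$ we then have
$$
B=(1-\sigma)\,G+\kappa\eps^2,\qquad G=\frac{2\lambda^k(1+\sigma)}{y+kx}.
$$
Here $G$ is a smooth function of $(h,\sigma,\eps)$ up to $h=0$. Its value $G_p$
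at $\sigma=1$, $\eps=0$ tends to $\e$ as $p\to\infty$. It suffices to show that
\begin{equation}\label{maj}
B\ge G_p\,(1-\sigma^p)/p.
\end{equation}
Since $|G-G_p|\le C(|1-\sigma|+|\eps|)$, for $|\sigma-1|\le1/4$ we obtain
$$
B-G_p\,\frac{1-\sigma^p}p\ge G_p\int_1^\sigma(t^{p-1}-1)\,dt-C(1-\sigma)^2.
$$
The integral increases with $p$, and for fixed $p$ it is asymptotic to
$(p-1)(1-\sigma)^2/2$ as $\sigma\to1$. Hence there is an absolute constant $\delta>0$
such that \eqref{maj} holds for $|\sigma-1|\le\delta$ and all large $p$.

If $\sigma\le1-\delta$, then $B\ge c$ by \eqref{limit}, while the right-hand side of
\eqref{maj} is $O(h)$. If $\sigma\ge1+\delta$ and $\xi\le3/2$, then $B\ge-C$, while
the right-hand side tends uniformly to $-\infty$. Finally, in the outer region
$B\ge-C\rho^p$ and $\sigma\ge4\rho/3$, and \eqref{maj} again holds for large $p$.
\end{proof}

\section{The differential inequality}\label{s:diff}

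Guided by Lemma~\ref{l:two}, we introduce variables $\alpha\ge0\ge\beta$, not both
zero, and $\eta\in\R$, and put
$$
f=\alpha+\beta+\eta,\qquad s=\tfrac12(\alpha^2+\beta^2),\qquad
r=\tfrac13(\alpha^3+\beta^3).
$$
For $(z_+,z_-,z_0)$ in $\R^3$ we set
$$
f'=z_++z_-+z_0,\qquad s'=\alpha z_++\beta z_-,\qquad r'=\alpha^2z_++\beta^2z_-,
$$
and for any function $F$ of $(f,s,r)$ we write
$$
F'=F_ff'+F_ss'+F_rr'=F_\alpha z_++F_\beta z_-+F_\eta z_0.
$$
Given $a$ in $[\beta,\alpha]$, define
\begin{align*}
E&=(B_f)'+a(B_s)'+a^2(B_r)'+B_sf'+B_r(af'+s'),\\
N&=w'(s'-af')+v'(r'-a^2f')+(w+2v\alpha)z_+^2+(w+2v\beta)z_-^2\\
&\qquad-wf'^2-v(af'+s')f',\\
Q&=N-E\,\phi'.
\end{align*}
Then $Q$ is a quadratic form in $(z_+,z_-,z_0)$. Where $|\xi|=3/2$, the derivatives may be
taken from either side.

\begin{proposition}\label{p:Q}
If $\kappa$ is a sufficiently small absolute constant and $p$ is large, then
$Q\ge0$ for all values of the parameters.
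\end{proposition}

\begin{proof}
The form $Q$ is unchanged by the substitution
\begin{equation}\label{sym}
(\alpha,\beta,\eta,a;\,z_+,z_-,z_0)\mapsto-(\beta,\alpha,\eta,a;\,z_-,z_+,z_0).
\end{equation}
So we need only consider the part of the inner region where $x\ge0$ and the part of the
outer region where $\xi\ge3/2$. By homogeneity, we may evaluate $Q$ at $s=1$. The first
three steps deal with the inner region.

\medskip
\emph{Step 1: the limit $h\to0$.}
Set $\tau=\alpha+\beta$ and $\omega=(1-\tau^2/4)^{1/2}$. Then $|\tau|\le\sqrt2$, and
$$
\alpha=\frac\tau2+\omega,\qquad\beta=\frac\tau2-\omega,\qquad
\vt=\tau-\frac{\tau^3}6,\qquad a=\frac\tau2+(2t-1)\,\omega
$$
for some $t$ in $[0,1]$. Since $X=px/2=\xi+O(h)$, we may regard $\xi$ as a smooth
function of $(h,X,\tau)$. We shall prove that $Q\ge0$ for all $(X,\tau,t)$ in
$$
\mathcal P=[0,2]\times[-\sqrt2,\sqrt2]\times[0,1],
$$
using the inner formulae throughout $\mathcal P$. This covers the case under consideration.

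As coordinates in $\R^3$ we take $f'$, $Z=s'-af'$ and $\zeta=\sqrt h\,z_0$. Since
$$
z_+=\frac{s'-\beta f'+\beta z_0}{2\omega},\qquad
z_-=\frac{\alpha f'-s'-\alpha z_0}{2\omega},
$$
the quantities $\sqrt h\,z_\pm$ and $\sqrt h\,r'$ are linear forms in $(f',Z,\zeta)$ with coefficients
smooth in $(\sqrt h,X,\tau,t)$. At $h=0$, the form $h(z_+^2+z_-^2)$ equals $\zeta^2/(2\omega^2)$.

Suppose that $F=s^{p/2-j}\widetilde F(h,\xi,\vt)$, with $j$ fixed and $\widetilde F$ smooth.
Then $2hF_f$, $2hF_s$ and $F_r$ are of the same type, and at $h=0$ their profiles are
$\widetilde F_\xi$, $\widetilde F$ and $\widetilde F_\vt$. Applying this to
\eqref{profiles}, we get
\begin{gather*}
4h^2E\equiv(\tB_{\xi\xi}+a\tB_\xi)f'+(\tB_\xi+a\tB)s',\qquad
4h^2w'\equiv2(\tw_\xi f'+\tw s'),\\
2hv'\equiv\tv_\xi f'+\tv s',\qquad \phi'\equiv\tphi_\xi f'.
\end{gather*}
Here $\equiv$ means equality up to $h$ times a linear form in $(f',s',r')$ with smooth
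coefficients. It follows that the coefficients of $4h^2Q$, as a form in $(f',Z,\zeta)$,
are smooth functions of $(\sqrt h,X,\tau,t)$ up to $h=0$. At $h=0$ this form equals
$$
Q_0=2(\tw_\xi f'+\tw s')Z+\frac{2\tw}{\omega^2}\,\zeta^2
-\tphi_\xi\bigl[(\tB_{\xi\xi}+a\tB_\xi)f'+(\tB_\xi+a\tB)s'\bigr]f',
$$
where the profiles are given by \eqref{limit} with $\xi=X$. Write
$$
T=\tanh X,\qquad Y=(1+T)X,\qquad
n=1+a-\frac\vt2=1+(2t-1)\,\omega+\frac{\tau^3}{12}.
$$
We substitute $s'=Z+af'$, and use the relation
$\tphi_\xi\,\e^{(1-\vt/2)X}=2\tw\,(1+T)$. The result is
\begin{multline}\label{Q0}
Q_0=2\tw\Bigl[Z^2+(Y-T)\,Z\,nf'+Y(nf')^2+(1+T)\,n(2-n)f'^2+\frac{\zeta^2}{\omega^2}\Bigr]\\
-\kappa\vt^2(1-T^2)\,(aZf'+a^2f'^2).
\end{multline}
On $[0,2]$ we have $0\le Y-T\le Y\le2(1+\tanh2)<4$. So the sum of the first three
terms in the bracket is at least $c\,(Z^2+Xn^2f'^2)$. Next,
$$
1-\omega-\frac{|\tau|^3}{12}\ge\Bigl(\frac18-\frac{\sqrt2}{12}\Bigr)\tau^2,
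$$
and the constant on the right is positive. Therefore $n\ge c\,(t+\tau^2)$ and
$2-n\ge c\,(1-t+\tau^2)$. Since $|\vt|\le|\tau|$, the last term in \eqref{Q0} is at most
$C\kappa\,(Z^2+\tau^2f'^2)$ in absolute value. We now fix $\kappa$ so small that this
term is absorbed. As $t(1-t+X)\le3t(1-t)+Xt^2$, we obtain
\begin{equation}\label{Q0low}
Q_0\ge c\,\bigl[Z^2+\zeta^2+\bigl(\tau^2+t(1-t+X)\bigr)f'^2\bigr].
\end{equation}

In particular, for small $h$ the form $4h^2Q$ is uniformly positive definite on the
plane $f'=0$. Let $S_h(X,\tau,t)$ be its minimum on the plane $f'=1$. This is a Schur
complement, and hence a smooth function of $(\sqrt h,X,\tau,t)$. We must show that
$S_h\ge0$ on $\mathcal P$. From \eqref{Q0low} we know that
\begin{equation}\label{S0}
S_0\ge c\,\bigl(\tau^2+t(1-t+X)\bigr).
\end{equation}

\medskip
\emph{Step 2: two exact identities.}
We claim that, for all small $h>0$,
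\begin{gather}
S_h=\partial_\tau S_h=0\qquad\text{at the points }(X,2hX,0),\label{exact}\\
S_h(0,\tau,t)=S_h(0,-\tau,1-t).\label{Ssym}
\end{gather}
The second identity follows from \eqref{sym}, because the coefficients of $Q$ are
continuous across $x=0$.

To prove the first, fix $p$, let $a=\beta$, and treat $\alpha$, $\beta$ and $\eta$
as independent variables. The numerator of $\eps$ vanishes at $\eta=0$, and its
derivative in $f$ is the denominator. Thus $\eps=\eta+O(\eta^2)$, where $O(\eta^2)$
stands for $\eta^2$ times a smooth function. In particular, $x=f=\tau$ when $\eta=0$, and the points in
\eqref{exact} are those where $a=\beta$ and $\eta=0$. By \eqref{ysq},
$$
x=\alpha+\beta+(1+k^{-2})\,\eta+O(\eta^2),\qquad y=\alpha-\beta+O(\eta^2).
$$
Since the first term of $B$ equals $\lambda^k(\lambda-px/2)$, we find that
\begin{equation}\label{Bexp}
B=\alpha^p-\frac p2\,\alpha^k(\alpha+\beta)
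-\frac{p(1+k^2)}{4k}\,\alpha^{k-1}(\alpha+\beta)\,\eta+O(\eta^2).
\end{equation}
Hence $B_{\beta\beta}=O(\eta^2)$.

The derivatives $B_\alpha$, $B_\beta$ and $B_\eta$ are the values of the polynomial
$b\mapsto B_f+bB_s+b^2B_r$ at $\alpha$, $\beta$ and $0$. So, for $a=\beta$,
$$
E=(B_\beta)'+\frac{B_\alpha-B_\beta}{\alpha-\beta}\,z_+
+\frac{B_\beta-B_\eta}{\beta}\,z_0.
$$
At $\eta=0$, this and \eqref{Bexp} give
\begin{equation}\label{Eexact}
E=-\frac{p(k-1)\alpha^k}{\alpha-\beta}\,z_++\frac{p(k-1)^2\alpha^k}{4k\beta}\,z_0.
\end{equation}
To compute $N$, note that
$$
s'-\beta f'=(\alpha-\beta)z_+-\beta z_0,\qquad
r'-\beta^2f'=(\alpha^2-\beta^2)z_+-\beta^2z_0.
$$
The coefficient of $z_-^2$ in $N$ is therefore $0$, for every $\eta$. The coefficients of $z_-z_+$ and of $z_-z_0$ are,
respectively,
\begin{align*}
(\alpha-\beta)w_\beta+(\alpha^2-\beta^2)v_\beta-2w-(\alpha+3\beta)v
&=\frac{\partial_\beta\bigl[(\alpha-\beta)^2(w+(\alpha+\beta)v)\bigr]}{\alpha-\beta},\\
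-\beta w_\beta-\beta^2v_\beta-2w-3\beta v
&=-\frac{\partial_\beta\bigl[\beta^2(w+\beta v)\bigr]}{\beta}.
\end{align*}
At $\eta=0$ we have $\lambda=\alpha$ and $\mu=-\beta$. By \eqref{forced}, these two
coefficients are then $\phi_\beta$ times the two coefficients in \eqref{Eexact}.

We conclude that the coefficients of $z_-z_+$ and $z_-z_0$ in $Q$ vanish at $\eta=0$, and that the
coefficient of $z_-^2$ is $-B_{\beta\beta}\phi_\beta=O(\eta^2)$. For $a=\beta$, the vector
$(f',Z,\zeta)=(1,0,0)$ is $(z_+,z_-,z_0)=(0,1,0)$. So the Schur complement $S_h$ is
$O(\eta^2)$ when $t=0$. This proves \eqref{exact}.

\medskip
\emph{Step 3: perturbation.}
Letting $h\to0$ in \eqref{exact} and \eqref{Ssym}, we see that $S_0$ vanishes on the
segment $\Sigma=\{\tau=t=0\}$ and at the point $P=(0,0,1)$. By \eqref{S0}, it has no
other zeros in $\mathcal P$. The same inequality shows that $\partial_tS_0\ge c$ and
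$\partial_\tau^2S_0\ge c$ on $\Sigma$, and that $\partial_XS_0\ge c$ at $P$.

Now $S_h\to S_0$ in $C^2(\mathcal P)$. So there is $\delta>0$ such that, for all small $h$,
\begin{align*}
\partial_tS_h>0\ \text{ and }\ \partial_\tau^2S_h>0
&\qquad\text{on }\mathcal P_1=\{|\tau|\le\delta,\ t\le\delta\},\\
\partial_XS_h>0
&\qquad\text{on }\mathcal P_2=\{X\le\delta,\ |\tau|\le\delta,\ t\ge1-\delta\}.
\end{align*}
On $\mathcal P_1$ we have $S_h(X,\tau,t)\ge S_h(X,\tau,0)\ge0$, by \eqref{exact} and
convexity in $\tau$. On $\mathcal P_2$ it follows that
$S_h(X,\tau,t)\ge S_h(0,\tau,t)=S_h(0,-\tau,1-t)\ge0$. On the rest of $\mathcal P$, the
function $S_0$ has a positive lower bound, so that $S_h>0$ for small $h$. This settles the
inner region.

\medskip
\emph{Step 4: the outer region.}
For $\xi\ge3/2$, formula \eqref{outer} reads
$$
B=s^{p/2}b_0+\frac{pf}3\,s^{(p-1)/2}b_1-\frac1p\Bigl(\frac{pf}3\Bigr)^p,\qquad
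\phi=\tfrac23\,\tphi(h,3/2)\,f.
$$
Write $|z|^2=z_+^2+z_-^2$. At $s=1$ we have $pf/3=\rho\ge1$ and $|s'|+|r'|\le C|z|$.
The functions $b_0$ and $b_1$ are bounded in $C^2$, uniformly in $h$. Hence
$$
-h^2E\,\phi'\ge c\,p\,\rho^{p-2}f'^2-C\rho\,\bigl(|f'|+|s'|+h|z|\bigr)\,|f'|.
$$
Here $w$ and $v$ do not depend on $f$, and
$$
h^2w'=\tfrac12\tw s'+O(h|z|),\qquad h^2v'=O(h|s'|+h^2|z|).
$$
Since $\tw\ge c$, for small $h$ we get
\begin{align*}
h^2N&\ge\tfrac12\tw s'^2+h\tw|z|^2
-C\bigl(|f'||s'|+f'^2+h|z|(|s'|+|f'|)+h^2|z|^2\bigr)\\
&\ge c\,(s'^2+h|z|^2)-Cf'^2.
\end{align*}
Adding the two estimates, we obtain $h^2Q\ge(c\,p\,\rho^{p-2}-C\rho^2)f'^2$, which is
nonnegative for large $p$.
\end{proof}

We now fix an absolute constant $p_0\ge4$ such that \eqref{wpos}--\eqref{phi2},
Lemma~\ref{l:major} and Proposition~\ref{p:Q} hold for $p\ge p_0$.

\begin{corollary}\label{c:mono}
Let $p\ge p_0$. Suppose that $u\in W^{3,q}(\T^d)$ for some $q>2$, and that $A=D^2u$
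belongs to $L^l(\T^d)$ for every $l<\infty$. Then
$$
\int_{\T^d}\dv\bigl(DB(A)\bigr)\cdot\nabla\bigl(\phi(A)\bigr)\le0.
$$
\end{corollary}

\begin{proof}
The fields $DB(A)$ and $\Gamma=wA+vA^2$ belong to $W^{1,2}$, because their gradients are
bounded by a multiple of $|A|^{p-2}|\nabla A|$. In view of \eqref{null}, it suffices to show that
\begin{equation}\label{point}
\sum_i\Bigl[\tr(\partial_iA\,\partial_i\Gamma)-\partial_if\,(\dv\Gamma)_i
-(\dv DB(A))_i\,\partial_i\phi\Bigr]\ge0
\end{equation}
almost everywhere. This expression vanishes almost everywhere on the set $A=0$. Two Sobolev
functions that agree on a set have the same gradient almost everywhere on that set. So
at the other points we may apply the chain rule separately on each of the smooth pieces.

Fix such a point, and rotate the coordinates so that $A=\diag(a_1,\dots,a_d)$ there.
For a given $i$, let $a=a_i$ and $z_j=\partial_iA_{jj}$. Take $\alpha$, $\beta$ and $z_\pm$ from
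Lemma~\ref{l:two}, and put $\eta=f-\alpha-\beta$ and $z_0=\partial_if-z_+-z_-$. Then
$f'$, $s'$ and $r'$ equal $\partial_if$, $\partial_is$ and $\partial_ir$. By
\eqref{divA},
$$
(\dv DB(A))_i=E,\qquad(\dv\Gamma)_i=aw'+a^2v'+wf'+v(af'+s').
$$
Moreover,
$$
\tr(\partial_iA\,\partial_i\Gamma)=w's'+v'r'+\sum_{j,l}(w+2va_j)(\partial_iA_{jl})^2.
$$
By \eqref{wpos} and \eqref{gram}, the last sum is at least
$(w+2v\alpha)z_+^2+(w+2v\beta)z_-^2$. Thus the $i$th term in \eqref{point} is at least
$Q$, and Proposition~\ref{p:Q} applies.
\end{proof}

\section{The upper bound}\label{s:flow}

Let $p\ge p_0$ and $u\in C^\infty(\T^d)$. We shall prove that
\begin{equation}\label{goal}
\int_{\T^d}B(D^2u)\le0.
\end{equation}
By Lemma~\ref{l:major}, this gives the inequality on the torus in
Theorem~\ref{t:main}~(i). It also gives $K(p,d)\le K_p$, since any function in
$C_c^\infty(\R^d)$ can be dilated into a period cube. In this section $C$ may depend on
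$p$, $d$ and $u$, but not on $\delta$ or $j$.

Let $\delta$ be the reciprocal of a positive integer. Starting from $u_0=u$, we solve successively
\begin{equation}\label{euler}
u_j-\delta\,\phi(D^2u_j)=u_{j-1},\qquad j=1,2,\dots
\end{equation}
A solution in $W^{2,2}$ is provided by Campanato's method of near operators
\cite{Ca}. Indeed, on the functions $g$ in $L^2$ with mean zero, consider the map
$$
g\mapsto\Delta(1-\delta C_0\Delta)^{-1}
\bigl[u_{j-1}+\delta\bigl(\phi(D^2\Delta^{-1}g)-C_0g\bigr)\bigr].
$$
The operator $D^2\Delta^{-1}$ is an isometry, and $\delta\Delta(1-\delta C_0\Delta)^{-1}$ has
norm at most $1/C_0$. By \eqref{phi2}, the map is a contraction with constant
$1-c_0/(2C_0)$. If $g$ is its fixed point, then $(1-\delta C_0\Delta)^{-1}$ applied to the bracket solves
\eqref{euler}.

Write $A_j=D^2u_j$, $f_j=\Delta u_j$ and $\phi_j=\phi(A_j)$. We need three facts about these functions.

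\medskip
\emph{Regularity.}
By \eqref{phi1}, $c_0\delta|f_j|\le|u_j-u_{j-1}|$. Induction on $j$, together with repeated use of the
Sobolev and Calder\'on--Zygmund inequalities, shows that $u_j\in W^{2,l}$ for all
$l<\infty$. For $j\ge1$, the same holds for $\phi_j=(u_j-u_{j-1})/\delta$.

By interpolation, there is $q>2$, depending on $d$, such that the norm of $D^2\Delta^{-1}$ on
$L^q$ is less than $2$. For a difference quotient $\mathcal D$, inequality \eqref{phi2} gives
$c_0|\mathcal Df_j|\le|\mathcal D\phi_j|+\frac12c_0|\mathcal DA_j|$. Taking $L^q$ norms and absorbing the
last term, we see that $u_j\in W^{3,q}$. Since $A_j-A_{j-1}=\delta D^2\phi_j$,
Corollary~\ref{c:mono} and an integration by parts yield
\begin{equation}\label{incr}
\int\tr\bigl(DB(A_j)\,(A_j-A_{j-1})\bigr)\ge0.
\end{equation}

\medskip
\emph{A uniform bound.}
If $M$ is negative semidefinite, then $|M|\le-\tr M$, so that $\phi(A+M)\le\phi(A)$ by \eqref{phi2}.
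As $\phi$ is Lipschitz, it follows that
$$
\phi_j-\phi_{j-1}\le C\delta\,\max(\Lambda_j,0)\qquad\text{almost everywhere},
$$
where $\Lambda_j$ is the largest eigenvalue of $D^2\phi_j$. We now use Bony's maximum principle
\cite{Bo,Li}: at a maximum point of a function in $W^{2,l}$ with $l>d$, the essential lower limit of
the largest eigenvalue of the Hessian is at most $0$. It gives
$\max\phi_j\le\max\phi_{j-1}$. The minimum is handled in the same way. Hence
$\norm{\phi_j}\infty\le\norm{\phi_0}\infty$, and by \eqref{phi1}
\begin{equation}\label{unif}
\norm{f_j}\infty\le C,\qquad\norm{A_j}{4p}\le C.
\end{equation}

\medskip
\emph{Energy estimates.}
Multiplying \eqref{euler} by $f_j$ and using \eqref{phi1}, we get
$2c_0\delta\norm{f_j}2^2\le\norm{\nabla u_{j-1}}2^2-\norm{\nabla u_j}2^2$. Further,
$\norm{A_j-A_{j-1}}2=\norm{f_j-f_{j-1}}2$ and $f_j-f_{j-1}=\delta\Delta\phi_j$. So \eqref{phi2} implies that
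$$
\frac{c_0}2\,\norm{A_j-A_{j-1}}2^2\le\int(\phi_j-\phi_{j-1})(f_j-f_{j-1})
\le\frac\delta2\,\bigl(\norm{\nabla\phi_{j-1}}2^2-\norm{\nabla\phi_j}2^2\bigr).
$$
The function $\phi_0$ is Lipschitz, and summation gives
\begin{equation}\label{energy}
\delta\sum_{j\ge1}\norm{f_j}2^2\le C,\qquad
\sum_{j\ge1}\norm{A_j-A_{j-1}}2^2\le C\delta.
\end{equation}

\medskip
We can now prove \eqref{goal}. By \eqref{energy}, there is $J\le\delta^{-2}$ such that
$\norm{f_J}2^2\le C\delta$. Because of \eqref{unif},
$$
\int B(A_J)\le C\norm{A_J}p^p\le C\norm{f_J}p^p\le C\delta.
$$
The gradient $DB$ is locally Lipschitz and homogeneous of degree $p-1$. Taylor's formula,
\eqref{incr}, H\"older's inequality and \eqref{unif} therefore give
\begin{align*}
\int B(A_{j-1})-\int B(A_j)
&\le C\int(|A_j|+|A_{j-1}|)^{p-2}\,|A_j-A_{j-1}|^2\\
&\le C\int(|A_j|+|A_{j-1}|)^{p-3/2}\,|A_j-A_{j-1}|^{3/2}\\
&\le C\,\norm{A_j-A_{j-1}}2^{3/2}.
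\end{align*}
We sum over $j\le J$ and use H\"older's inequality and \eqref{energy}, to obtain
$$
\int B(D^2u)\le C\delta+CJ^{1/4}\delta^{3/4}\le C\delta^{1/4}.
$$
Letting $\delta\to0$, we arrive at \eqref{goal}.

\section{Lower bounds}\label{s:low}

We use staircase laminates, as in \cite{CFM,BSV}. Diagonal entries that are not
displayed are zero. Let $D=\diag(1,-1)$, fix a real number $b<1$, and let $q=1+\delta$ with
$\delta>0$ small. One \emph{step} of the staircase starts from an atom at $tD$. We split its
first entry into $bt$ and $qt$, and then split the second entry of $\diag(qt,-t)$ into
$-bqt$ and $-qt$. The fraction of the mass that reaches $qtD$ is
\begin{equation}\label{pi}
\pi_\delta=\frac{1-b}{q-b}\cdot\frac{1-bq}{q-bq}=1-\frac{2\delta}{1-b}+O(\delta^2).
\end{equation}
The rest stays at $\diag(bt,-t)$ and $\diag(qt,-bqt)$.

The inequality $K(p,d)\ge K_p$ for $p>2$ is contained in \cite{BSV}, but the argument is short.
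Take $b=1-2/p$. Then $\pi_\delta q^p=1+O(\delta^2)$, and $|A|=K_p|\tr A|$ at the atoms that
stay behind. Split $0$ into the four matrices $\diag(\pm1,\pm1)$, and perform
$\lfloor\delta^{-2}\rfloor$ steps starting from $D$. Each step leaves behind a contribution of
order $\delta$ to $\int|A|^p\,d\nu$, so that these contributions add up to a quantity of order $1/\delta$.
The other four atoms contribute $O(1)$. Letting $\delta\to0$ in \eqref{lam}, we get
$K(p,d)\ge K_p$. Part (i) of Theorem~\ref{t:main} is proved.

\medskip
For part (ii), we work with diagonal $3\times3$ matrices. The function $|A|^2-f^2$ is
affine in each diagonal entry, so its integral against a laminate equals its value at the
barycentre. The derivative of $|A|^p-K_p^p|f|^p$ with respect to $p$, at $p=2$, is
$$
F(A)=|A|^2\log|A|-f^2\log|f|-f^2.
$$
By \eqref{lam}, it is enough to find one laminate with barycentre $0$ for which $\int F\,d\nu>0$.

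Suppose that there is none. Let $F^*(A)$ be the supremum of $\int F\,d\nu$ over the
laminates with barycentre $A$. Then $F^*\ge F$, and a splitting cannot increase the integral of
$F^*$. As $F^*(0)=0$, the number $L=F^*(D)$ is finite. By scaling,
$$
F^*(tD)=t^2(L+2\log t)\qquad\forall t>0.
$$
We apply one step of the staircase at $D$ and let $\delta\to0$. By \eqref{pi}, the terms of first
order in $\delta$ give
$$
1-b-bL+F\bigl(\diag(1,-b)\bigr)\le0.
$$
Since $F(\diag(1,-b))=-1+3b+O(b^2)$ and $b$ may have either sign, we must have $L=2$.

We now use the third entry to show that $L>2$. Let $\eta>0$ be small. Splitting this entry of $D$
into $\pm\eta$ and using the symmetries of $F$, we get $L\ge F^*(\diag(1,-1,\eta))$. Write
$$
A(x,y)=\diag(x-\eta/2,\,-y-\eta/2,\,\eta),
$$
so that $\diag(1,-1,\eta)=A(1+\eta/2,1-\eta/2)$. The matrix $A(x,0)$ has trace $x$ and
squared norm $x^2-\eta x+3\eta^2/2$. Hence $F(A(x,0))=H(x,\eta)$ and $F(A(0,y))=H(y,-\eta)$, where
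\begin{equation}\label{H}
H(x,\eta)=\bigl(\tfrac32\eta^2-\eta x\bigr)\log x-x^2-\tfrac12\eta x+\eta^2+O(|\eta|^3/x)
\qquad\text{for }x\ge1.
\end{equation}

First split $y=1-\eta/2$ into $0$ and $1+3\eta/2$. The atom at $y=0$ contributes
$$
\frac{2\eta}{1+3\eta/2}\;H(1+\eta/2,\eta)=-2\eta+O(\eta^3)
$$
to the integral of $F$. The other atom lies on the line $(x,y)=(t-\eta/2,t+\eta/2)$, at $t=1+\eta$. We move it along
this line up to $t=T$, by splitting alternately $x$ into $0$ and $x+\delta$, and $y$ into $0$ and
$y+\delta$. Its mass at $(x,y)$ is $(1-\eta^2/4)/(xy)$. As $\delta\to0$, the contribution of the atoms left
behind tends to
$$
\Bigl(1-\frac{\eta^2}4\Bigr)\int_{1+\eta}^T\frac{xH(x,\eta)+yH(y,-\eta)}{(xy)^2}\,dt.
$$
By \eqref{H}, the numerator equals $-2t^3+\eta^2t\,(5\log t+5/2)+O(\eta^3)$. So the integrand is
$$
-\frac2t+\frac{\eta^2}{t^3}\Bigl(5\log t+\frac32\Bigr)+O(\eta^3t^{-2}),
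$$
and the integral equals $-2\log T+2\log(1+\eta)+2\eta^2+O(\eta^3)+o(1)$ as $T\to\infty$.

The final atom is at $\diag(T-\eta,-T-\eta,\eta)$. Three further splittings carry all but a
fraction $O(1/T)$ of its mass to $TD$, and put the rest on matrices of norm $O(T)$. The
value of $F^*$ at this atom is therefore at least $T^2(2+2\log T)-O(T\log T)$. Adding the three
contributions and letting $T\to\infty$, we obtain
$$
L\ge-2\eta+\Bigl(1-\frac{\eta^2}4\Bigr)\bigl(2+2\log(1+\eta)+2\eta^2\bigr)+O(\eta^3)
=2+\frac{\eta^2}2+O(\eta^3).
$$
For small $\eta$ this contradicts $L=2$, and part (ii) of Theorem~\ref{t:main} follows.

\end{document}
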